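# Complex interpolation of the essential norm: arbitrary function lattices, and a counterexample to Calderón's compactness problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Marín proved an interpolation inequality for the essential norm of operators into order continuous function lattices on which the Hardy–Littlewood maximal operator is bounded. For the complex method we show that the measure of non-compactness interpolates, with an absolute constant, for every target couple of Banach function lattices. The inequality for the essential norm follows whenever the interpolated target has the bounded compact approximation property. We then show that the lattice hypothesis cannot be dropped: there is an operator that is compact at both endpoints and is compact on none of the complex interpolation spaces. This answers Calderón's problem in the negative. The same construction shows that $H^\infty$ fails the approximation property.

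## 1. Introduction

All spaces are complex. Let $(X_0,X_1)$ and $(Y_0,Y_1)$ be Banach couples, and let $T:X_0+X_1\to Y_0+Y_1$ be linear with bounded restrictions $T_j:X_j\to Y_j$. For $0<\theta<1$ write $X_\theta=[X_0,X_1]_\theta$, $Y_\theta=[Y_0,Y_1]_\theta$ and $T_\theta:X_\theta\to Y_\theta$.

The essential norm $\|S\|_e$ is the distance from $S$ to the compact operators. The measure of non-compactness $\beta(S)$ is the infimum of the $r$ such that finitely many balls of radius $r$ cover the image of the unit ball. Thus $\beta(S)\le\|S\|_e$, and both vanish exactly when $S$ is compact. We study the inequality
$$\|T_\theta\|_e\le C\,\|T_0\|_e^{1-\theta}\|T_1\|_e^{\theta}.\tag{1}$$

A *Banach function lattice* is a Banach space $Y$ of measurable functions such that $|f|\le |g|$ and $g\in Y$ imply $f\in Y$ and $\|f\|\le\|g\|$. A space has the *compact approximation property* if its identity is a limit of compact operators, uniformly on compact sets. The property is *$\lambda$-bounded* if these operators can be taken of norm at most $\lambda$.

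### Previous results

Marín [17, Theorem 5.3] proved (1) when $Y_0,Y_1$ are order continuous function lattices over a space of homogeneous type and the maximal operator $\mathcal M$ is bounded on the target spaces. His constant depends on the norms of $\mathcal M$. His theorem also covers other interpolation methods, which we do not consider.

Earlier estimates for $\beta(T_\theta)$ also impose extra hypotheses on the couples [21, 22]. For the real method, $\beta$ interpolates for all couples [5], and the essential norm does so under approximation hypotheses [1].

The qualitative question goes back to Calderón [4]: if $T_0$ is compact, must $T_\theta$ be compact? It has remained open even when both $T_0$ and $T_1$ are compact; see [6, 9, 17]. The answer is positive if $X_0$ is a UMD space or $(X_0,X_1)$ is a couple of function lattices (Cwikel and Kalton [7]). It is also positive if $Y_0,Y_1$ are function lattices and either both have the Fatou property or one is order continuous (Cwikel [6]).

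### New results

**Theorem A.** *Let $Y_0,Y_1$ be any Banach function lattices on the same $\sigma$-finite measure space, and let $(X_0,X_1)$ be any Banach couple. Then*
$$\beta(T_\theta)\le 144\,\beta(T_0)^{1-\theta}\beta(T_1)^\theta .$$
*If $Y_\theta$ has the $\lambda$-bounded compact approximation property, then*
$$\|T_\theta\|_e\le144(1+\lambda)\,\beta(T_0)^{1-\theta}\beta(T_1)^\theta .$$

Under Marín's hypotheses, dyadic averaging operators of finite rank converge strongly to the identity on $Y_0$ and $Y_1$ [17, Proposition 4.2], and hence on $Y_\theta$. So, up to the value of the constant, Theorem A contains his theorem for the complex method.

Theorem A needs no maximal operator, metric structure, order continuity or Fatou property. For targets $L^{q_j}(v_j)$ with $1\le q_j<\infty$, it gives (1) with $C=288$ for all weights. By [10], it also gives (1) for variable Lebesgue spaces with arbitrary bounded exponents. Its qualitative case removes the extra hypotheses of [6].

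Without the lattice structure, even the qualitative statement fails.

**Theorem B.** *There are Banach couples and an operator $T$ such that $T_0$ and $T_1$ are both compact, but $T_\theta$ is not compact for any $\theta\in(0,1)$. One can arrange either of the following:*

1. *each $X_j$ is isometric to an $L^1$-space and each $Y_j$ to an $L^\infty$-space;*
2. *all four spaces are separable and reflexive, and $T$ is an inclusion map.*

Theorem B contradicts the main claim of the preprint [20]. The proof of Proposition 1 there extends the coordinate functionals of a basic sequence in $A_0\cap A_1$ continuously to the closed span in $A_0$. These functionals need not be continuous for the weaker norm.

Our construction also settles the approximation problem for the space $H^\infty$ of bounded analytic functions on the disc (see [19]). Bourgain and Reinov [3] had shown that $H^\infty$ has the approximation property "up to a logarithm".

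**Theorem C.** *$H^\infty$ fails the compact approximation property. In particular, it fails the approximation property.*

Section 2 proves Theorem A. Sections 3–5 are independent of it.

## 2. Proof of Theorem A

Fix $\theta$. Let $\Psi$ be the set of finitely supported sequences $\psi=(\psi_k)_{k\in\mathbb Z}$ in $(Y_0+Y_1)^*$ such that
$$\sum_k 2^{(j-\theta)k}|\psi_k(v)|\le\|v\|_{Y_j}\qquad(v\in Y_j,\ j=0,1).\tag{2}$$
Put $\Sigma=\{\sum_k\psi_k:\psi\in\Psi\}$. The first lemma is in the spirit of Lozanovskii's duality theorem and Ovchinnikov's method [18].

**Lemma 1.** *If $y\in Y_0\cap Y_1$, then $\|y\|_{Y_\theta}\le9\sup_{\xi\in\Sigma}|\xi(y)|$.*

*Proof.* Multiplication by a unimodular function is an isometry of the couple, so we may assume $y\ge0$ and $\|y\|_{Y_\theta}=1$. Let $\mathcal C$ be the convex set of pairs $(a_0,a_1)\in Y_0\times Y_1$ of nonnegative functions with $a_0^{1-\theta}a_1^\theta\ge y$.

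Every such pair satisfies $\max_j\|a_j\|_{Y_j}\ge1$. Indeed, on $\{y>0\}$ let $b$ be $\log(a_1/a_0)$ truncated to $[-M,M]$. The analytic function $e^{(z-\theta)b}y$ equals $y$ at $z=\theta$. On $\operatorname{Re}z=j$ its modulus is at most $a_j+e^{-M\min(\theta,1-\theta)}y$. Now let $M\to\infty$.

By the Hahn–Banach theorem there are functionals $\varphi_j$ of norm at most $1$ on the real parts of $Y_j$ such that $\varphi_0(a_0)+\varphi_1(a_1)\ge1$ on $\mathcal C$. They are positive because $\mathcal C$ is upward closed. For $0\le v\in Y_0+Y_1$ put
$$\mu_k(v)=\inf\{\varphi_0(b)+2^{-k}\varphi_1(c):\ v=b+c,\ 0\le b\in Y_0,\ 0\le c\in Y_1\}.$$
By Riesz decomposition, $\mu_k$ is additive, so it extends to a positive linear functional on $Y_0+Y_1$. The infimum is a nondecreasing concave function of the parameter $2^{-k}$. Hence
$$\Delta_k=\mu_k-\mu_{k+1},\qquad \rho_k=2\Delta_k-\Delta_{k-1}=3\mu_k-2\mu_{k+1}-\mu_{k-1}$$
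are positive functionals. On the positive cones of $Y_0$ and $Y_1$ respectively, telescoping gives
$$\sum_{|k|\le M}\rho_k\le2\mu_{-M}\le2\varphi_0,\qquad \sum_{|k|\le M}2^k\rho_k\le2^{M+1}\Delta_M\le2\varphi_1 .$$
Since $|\rho_k(v)|\le\rho_k(|v|)$, the sequence $(\frac12 2^{\theta k}\rho_k)_{|k|\le M}$ belongs to $\Psi$. The sum $S=\sum_k2^{\theta k}\mu_k(y)$ is finite because $y\in Y_0\cap Y_1$. Letting $M\to\infty$, we obtain
$$\sup_{\xi\in\Sigma}|\xi(y)|\ge\tfrac12(2^\theta-1)(2^{1-\theta}-1)S\ge\tfrac12(\log 2)^2\,\theta(1-\theta)S.\tag{3}$$

Given $\varepsilon>0$, choose nonnegative decompositions $y=b_k+c_k$ with
$$\sum_k2^{\theta k}\big(\varphi_0(b_k)+2^{-k}\varphi_1(c_k)\big)\le S+\varepsilon .$$
We may take $b_k=0$ for large positive $k$ and $c_k=0$ for large negative $k$. Then $a_0=\sum2^{\theta k}b_k$ and $a_1=\sum2^{(\theta-1)k}c_k$ converge in $Y_0\cap Y_1$ and are positive on $\{y>0\}$. Pointwise, for every $s>0$,
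$$a_0+sa_1\ge y\sum_k2^{\theta k}\min(1,s2^{-k})\ge y\int_0^\infty x^{\theta-1}\min(1,s/x)\,dx=\frac{y\,s^\theta}{\theta(1-\theta)}.$$
Taking $s=a_0/a_1$ shows that $2\theta(1-\theta)(a_0,a_1)\in\mathcal C$. Hence $2\theta(1-\theta)(S+\varepsilon)\ge1$. The supremum in (3) is therefore at least $(\log2)^2/4>1/9$. ∎

Replacing $X_j$ by the closure of $X_0\cap X_1$ in $X_j$ does not change $X_\theta$ [2, Theorem 4.2.2] and does not increase $\beta(T_j)$. So assume that $X_0\cap X_1$ is dense in both spaces. It is always dense in $X_\theta$.

For $\xi\in(Y_0+Y_1)^*$ and $\alpha\in\{0,\theta,1\}$ put $|\xi|_\alpha=\|\xi\circ T\|_{X_\alpha^*}$. Every finite sum $G(z)=\sum2^{kz}\xi_k$ satisfies
$$|G(\theta)|_\theta\le\Big(\int|G(it)|_0\,P_0(t)\,dt\Big)^{1-\theta}\Big(\int|G(1+it)|_1\,P_1(t)\,dt\Big)^{\theta}.\tag{4}$$
Here $P_0,P_1$ are the Poisson kernels of the strip at $\theta$, normalized to have integral $1$; they satisfy $P_j(t)\le C_\theta e^{-\pi|t|}$. To get (4), apply the corresponding scalar inequality [2, Lemma 4.3.2] to $G(z)(Tf(z))$, where $f$ is in Calderón's space $\mathcal F(X_0,X_1)$.

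The next proof separates large and small Fourier coefficients, an idea used in [7].

**Lemma 2.** *If $R>8\beta(T_0)^{1-\theta}\beta(T_1)^\theta$, then $\Sigma$ has a finite $R$-net for the seminorm $|\cdot|_\theta$.*

*Proof.* Choose $r_j>2\beta(T_j)$ and $\varepsilon>0$ with $4(r_0+\varepsilon)^{1-\theta}(r_1+\varepsilon)^\theta<R$. By density, the image of the unit ball of $X_j$ has a finite $r_j$-net in $T(X_0\cap X_1)$. So there is a finite set $V\subset Y_0\cap Y_1$ such that
$$|\xi|_j\le r_j\|\xi\|_{Y_j^*}+\sum_{v\in V}|\xi(v)|\qquad(j=0,1).\tag{5}$$

Take any sequence $\psi^n\in\Psi$ and put $G^n(z)=\sum_k2^{(z-\theta)k}\psi^n_k$. It suffices to find $n\ne n'$ with $|G^n(\theta)-G^{n'}(\theta)|_\theta<R$.

Let $\eta>0$. Call $k$ *heavy* for $n$ if $2^{(j-\theta)k}|\psi_k^n(v)|>\eta$ for some $j$ and some $v\in V$. By (2), the number of heavy indices is bounded independently of $n$.

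Let $L^n$ be the part of $G^n$ coming from the other indices. For $v\in V$, the function $t\mapsto L^n(j+it)(v)$ is a trigonometric polynomial of period $2\pi/\log2$. The squared moduli of its coefficients sum to at most $\eta\|v\|_{Y_j}$. The periodization of $P_j$ is bounded, so by Parseval's identity we can fix $\eta$ such that
$$\sum_{v\in V}\int|L^n(j+it)(v)|\,P_j(t)\,dt\le\varepsilon\qquad\text{for all }n,j.\tag{6}$$

Pass to a subsequence along which the heavy indices are $k_1(n)<\dots<k_d(n)$, with $d$ fixed, and each $k_a(n)$ is constant or tends to $\pm\infty$. Put $j_a=1$ if $k_a(n)\to+\infty$, and $j_a=0$ otherwise. With $\xi_a^n=2^{(j_a-\theta)k_a(n)}\psi^n_{k_a(n)}$ we have
$$G^n(z)-L^n(z)=\sum_a2^{(z-j_a)k_a(n)}\xi_a^n .$$
The numbers $\xi_a^n(v)$ for $v\in V$, and $2^{(j-j_a)k_a(n)}$ for $j=0,1$, are bounded. After passing to a further subsequence and relabelling, the functions
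$$E^n(z)=\sum_a2^{(z-j_a)k_a(n)}\xi_a^1$$
therefore satisfy
$$\sum_{v\in V}|(G^n-L^n-E^n)(j+it)(v)|\le\varepsilon\qquad\text{for all }n,j,t.\tag{7}$$

Consider the $a$-th term of $E^n(j+it)$. If $k_a$ is constant or $j_a=j$, it is a unimodular multiple of $2^{(j-\theta)k_a(1)}\psi^1_{k_a(1)}$. Otherwise it tends to $0$ in norm, uniformly in $t$. By (2), uniformly in $t$,
$$\|(G^n-E^n)(j+it)\|_{Y_j^*}\le2+o(1).$$
At $z=\theta$, the terms with $k_a(n)\to\pm\infty$ tend to $0$ and the others are constant. So $E^n(\theta)$ converges in $(Y_0+Y_1)^*$ to some $\xi$. Applying (4)–(7) to $G^n-E^n$ gives
$$\limsup_n|G^n(\theta)-\xi|_\theta\le(2r_0+2\varepsilon)^{1-\theta}(2r_1+2\varepsilon)^\theta<R/2 .$$
The lemma follows. ∎

*Proof of Theorem A.* Let $\xi_1,\dots,\xi_N$ be the net from Lemma 2. Partition the set $\{x\in X_0\cap X_1:\|x\|_{X_\theta}\le1\}$ into finitely many pieces on which every $\xi_i\circ T$ oscillates by at most $\varepsilon$. If $x,x'$ lie in the same piece, then $|\xi(Tx-Tx')|\le2R+\varepsilon$ for all $\xi\in\Sigma$. Lemma 1 gives $\|Tx-Tx'\|_{Y_\theta}\le9(2R+\varepsilon)$. By density $\beta(T_\theta)\le18R$, which proves the first assertion.

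For the second, cover the image of the unit ball by finitely many balls of radius $r>\beta(T_\theta)$. Choose a compact operator $P$ on $Y_\theta$, with $\|P\|\le\lambda$, that moves each centre by at most $\varepsilon$. Then $\|T_\theta-PT_\theta\|\le(1+\lambda)r+\varepsilon$. ∎

## 3. The main construction

Identify $\mathbb T=\mathbb R/\mathbb Z$ with $[0,1)$. Write $e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t$ to $\mathbb Z$. An *analytic polynomial* is a trigonometric polynomial with frequencies $\ge0$.

Let $\Omega=\{1,2,\dots\}\times\mathbb T$, with Lebesgue measure on each copy of $\mathbb T$, and let $\Omega_k=\{(n,t):n\ge k\}$. A *kernel* is a function $A$ on $\Omega\times\Omega$. Its *blocks* are $A_{mn}(s,t)=A((m,s),(n,t))$. A kernel has *finite rank* if it is a finite sum of products $f(\xi)g(\xi')$ of bounded measurable functions. It is *approximable* if it is a uniform limit of finite-rank kernels.

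Let $\mathcal P$ be the space of bounded functions $f$ on $\Omega$ such that each $f(n,\cdot)$ is a trigonometric polynomial with frequencies $\ge1$. Let $\mathcal P\otimes\mathcal P$ be the algebraic tensor product.

**Proposition 3.** *There are kernels $h_k\in\mathcal P\otimes\mathcal P$ vanishing off $\Omega_k\times\Omega_k$, and analytic polynomials $w_n,\kappa_n$ with*
$$|w_n|\le1,\qquad \int w_n\to1,\qquad|\kappa_n|\le2,\qquad\kappa_n(0)\to1,$$
*such that the following kernel $H$ is approximable:*
$$H_{mn}(s,t)=\sum_{k=1}^{\min(m,n)}(h_k)_{mn}(s,t)+\delta_{mn}\,w_n(s)w_n(t)\,\kappa_n(s-t).\tag{8}$$

The idea is to attach to each point a word whose letters have a time and a level. The first time $\ell_k$ at which two words differ in the levels $\le k$ is a finite-rank kernel. Each letter of level $k$ is a Reed–Solomon check symbol for the earlier letters of level $k+1$. Once two words differ at level $k+1$, they can go on agreeing at level $k$ only through rare coincidences. Rare events can be detected by analytic functions of mean zero, which we add up as in a Hardy martingale [14]. This makes $\ell_k-\ell_{k+1}$ uniformly close to a kernel that is analytic in both variables.

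**Lemma 4.** *Let $0<\varepsilon<1$, and let $E\subset\mathbb T$ be a finite union of arcs with $|E|\le\varepsilon^2$. There is an analytic polynomial $w$ with $|w|\le1$, $|w|\le\varepsilon$ on $E$, and $|1-\int w|\le2\varepsilon$. Consequently $p=\int w-w$ has frequencies $\ge1$ and satisfies $|p|\le2$, and $|p-1|\le3\varepsilon$ on $E$.*

*Proof.* Take a smooth $u\ge0$ with $u\ge1/\varepsilon$ on $E$ and $\int u\le2\varepsilon$. Let $\tilde u$ be its conjugate function. Then $(1+u+i\tilde u)^{-1}$ lies in the disc algebra and has mean $(1+\int u)^{-1}$. Its modulus is at most $1$ everywhere and at most $\varepsilon/(1+\varepsilon)$ on $E$. Let $w$ be a Fejér mean of this function of sufficiently high order. ∎

*Proof of Proposition 3.*

**Step 1: codes.** For $k\ge1$ let
$$D_k=\{j2^{-k}:0<j<2^k,\ j\text{ odd}\},\qquad D_{\le k}=D_1\cup\dots\cup D_k,\qquad q_k=2^{8k}.$$
Thus $|D_k|=2^{k-1}$. Let $\mathbb F_k$ be the field with $q_k$ elements, labelled by $0,\dots,q_k-1$. The alphabet of level $k$ is the disjoint union
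$$\mathcal A_k=\mathbb F_k^2\ \sqcup\ \{0,\dots,q_k^2-1\}.$$
We call its two kinds of elements *pairs* and *digits*.

Fix $\tau\in D_k$. Since $|\mathcal A_{k+1}|=2^{16k+17}\le q_k^8$, there are at most $q_k^{2^{k+3}}$ strings
$$u\in\mathcal A_{k+1}^{\,D_{k+1}\cap(0,\tau)}.$$
Assign to them distinct polynomials $P_{\tau,u}$ over $\mathbb F_k$ of degree less than $2^{k+3}$.

For $u\ne u'$, the polynomials $P_{\tau,u}$ and $P_{\tau,u'}$ agree at fewer than $2^{k+3}$ points. So the set
$$E_{\tau,u,u'}=\{t\in[0,1):P_{\tau,u}(\lfloor q_kt\rfloor)=P_{\tau,u'}(\lfloor q_kt\rfloor)\}$$
has measure at most $2^{k+3}/q_k\le4^{-k}$. Let $p_{\tau,u,u'}$ be the function $p$ of Lemma 4 for this set, with $\varepsilon=2^{-k}$.

**Step 2: words.** Let $\xi=(n,t)$ and $Q_n=q_{n+1}^2$. We define letters $\omega_\tau(\xi)\in\mathcal A_k$ for $\tau\in D_k$, by downward induction on $k=n+1,n,\dots,1$.

- If $\tau=(j-\frac12)2^{-n}\in D_{n+1}$, where $1\le j\le2^n$, then $\omega_\tau(\xi)$ is the $j$-th digit of $t$ in base $Q_n$, namely $\lfloor Q_n^jt\rfloor\bmod Q_n$.
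- If $\tau=j2^{-n}\in D_k$ with $k\le n$, put
$$N_{n,\tau}=q_{n+1}Q_n^j,\qquad x=\lfloor q_kN_{n,\tau}t\rfloor\bmod q_k,\qquad u_\tau(\xi)=(\omega_\sigma(\xi))_{\sigma\in D_{k+1},\,\sigma<\tau}.$$
Then $\omega_\tau(\xi)$ is the pair $(x,P_{\tau,u_\tau(\xi)}(x))$.

In the second case $q_kq_{n+1}$ divides $Q_n$, so $x$ is determined by the first $j+1$ digits of $t$. Induction on time gives:

> **(W)** The letters of $(n,t)$ at times $<j2^{-n}$ are determined by the first $j$ digits of $t$.

From now on $\xi=(m,s)$, $\xi'=(n,t)$ and $r=\min(m,n)$. For $1\le k\le r+1$ let $\ell_k(\xi,\xi')$ be the least $\tau\in D_{\le k}$ with $\omega_\tau(\xi)\ne\omega_\tau(\xi')$, or $1$ if there is none. Clearly $\ell_{k+1}\le\ell_k$. Since a digit is never a pair,
$$\ell_{r+1}=2^{-r-1}\qquad\text{if }m\ne n.\tag{9}$$

**Step 3: approximating $\ell_k-\ell_{k+1}$.** Let $k\le r$ and $\tau\in D_k$. If $\ell_{k+1}<\tau\le\ell_k$, then $\ell_{k+1}\in D_{k+1}$, and so $u_\tau(\xi)\ne u_\tau(\xi')$. We can therefore define, on $\Omega_k\times\Omega_k$,
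$$g_k(\xi,\xi')=2^{1-k}\sum_{\substack{\tau\in D_k\\ \ell_{k+1}<\tau\le\ell_k}}p(N_{m,\tau}s)\,p(N_{n,\tau}t),\qquad p=p_{\tau,u_\tau(\xi),u_\tau(\xi')}.$$

Consider a term with $\tau<\ell_k$. Then $\omega_\tau(\xi)=\omega_\tau(\xi')$, so both $N_{m,\tau}s$ and $N_{n,\tau}t$ lie in $E_{\tau,u_\tau(\xi),u_\tau(\xi')}$ modulo $1$. The term therefore differs from $1$ by at most $9\cdot2^{-k}$.

There is at most one other term, and it differs from $1$ by at most $5$. The number of terms differs from $2^{k-1}(\ell_k-\ell_{k+1})$ by at most $1$. Hence
$$|g_k-(\ell_k-\ell_{k+1})|\le(9+10+2)\,2^{-k}=21\cdot2^{-k}.\tag{10}$$

**Step 4: making $g_k$ analytic.** For $\tau\in D_k$ and $\xi\in\Omega_k$, define the *past*
$$v_\tau(\xi)=(\omega_\sigma(\xi))_{\sigma\in D_{\le k+1},\,\sigma<\tau}.$$
It takes only finitely many values on $\Omega_k$. Let $\chi_{\tau,v}$ be the indicator of $\{\xi\in\Omega_k:v_\tau(\xi)=v\}$.

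The condition $\ell_{k+1}<\tau\le\ell_k$ says that the two pasts are different but agree at all times in $D_{\le k}$. Let $\mathcal R_\tau$ be the finite set of such pairs of pasts. Each pair $(v,v')$ determines the function $p=p_{\tau,v,v'}$ used above. Thus
$$g_k=2^{1-k}\sum_{\tau\in D_k}\ \sum_{(v,v')\in\mathcal R_\tau}\chi_{\tau,v}(m,s)\,p_{\tau,v,v'}(N_{m,\tau}s)\ \chi_{\tau,v'}(n,t)\,p_{\tau,v,v'}(N_{n,\tau}t).\tag{11}$$

Let $F_N$ be the Fejér kernel with frequencies in $(-N,N)$. Put $\tilde\chi_{\tau,v}(n,\cdot)=F_{N_{n,\tau}}*\chi_{\tau,v}(n,\cdot)$, and define $\tilde g_k$ by (11) with $\tilde\chi$ in place of $\chi$. Both $(\chi_{\tau,v})_v$ and $(\tilde\chi_{\tau,v})_v$ are nonnegative partitions of unity on $\Omega_k$. Hence $|g_k|\le4$ and $|\tilde g_k|\le4$.

Put $\rho_n=q_{n+1}^{-1/2}=2^{-4n-4}$ and
$$C_n=\{t\in\mathbb T:\|Q_n^jt\|\ge\rho_n\text{ for }1\le j\le2^n\}.$$
Let $t\in C_n$ and $\tau=j2^{-n}$. By (W), $v_\tau(n,\cdot)$ is constant on the open arc of radius $d=\rho_nQ_n^{-j}$ about $t$. Since $F_N(x)\le1/(4N\|x\|^2)$, the mass of $F_{N_{n,\tau}}$ outside $(-d,d)$ is at most $1/(2N_{n,\tau}d)=\rho_n/2$. So $\sum_v|\tilde\chi_{\tau,v}-\chi_{\tau,v}|(n,t)\le\rho_n$, and
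$$|\tilde g_k-g_k|\le4(\rho_m+\rho_n)\qquad(s\in C_m,\ t\in C_n).\tag{12}$$

The complement of $C_n$ has measure at most $2^{n+1}\rho_n\le4^{-n}$. Let $w_n$ be the function $w$ of Lemma 4 for this complement, with $\varepsilon=2^{-n}$. Put $W(\xi,\xi')=w_m(s)w_n(t)$, and define
$$h_k=W\tilde g_k\ \text{ on }\Omega_k\times\Omega_k,\qquad h_k=0\ \text{ elsewhere}.$$

In the product $w_n(t)\,\tilde\chi_{\tau,v}(n,t)\,p(N_{n,\tau}t)$, the three factors have frequencies $\ge0$, $>-N_{n,\tau}$ and $\ge N_{n,\tau}$ respectively. So the product has frequencies $\ge1$, and it is bounded by $2$. Hence $h_k\in\mathcal P\otimes\mathcal P$.

At points of $\Omega_k\times\Omega_k$ where (12) does not apply, we have $|W|\le2^{-k}$. So $|h_k-Wg_k|\le8\cdot2^{-k}$ throughout $\Omega_k\times\Omega_k$. By (10),
$$|h_k-W(\ell_k-\ell_{k+1})|\le29\cdot2^{-k}\qquad\text{on }\Omega_k\times\Omega_k.\tag{13}$$

**Step 5: the diagonal blocks.** Let $L=2^n\log Q_n$ and
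$$\Lambda_n(x)=\min\big(1,\ L^{-1}\log(1/\|x\|)\big).$$
The number $1+e^{-L}-e(x)$ has positive real part. Its modulus lies between $\max(e^{-L},\|x\|)$ and $8$ times that quantity. Therefore $-L^{-1}\log(1+e^{-L}-e(x))$ differs from $\Lambda_n(x)$ by at most $(\log8+\pi/2)/L\le2^{-n-1}$. A partial sum of its power series gives an analytic polynomial $\kappa_n$ with $|\kappa_n-\Lambda_n|\le2^{-n}$. In particular $|\kappa_n|\le2$ and $\kappa_n(0)\to1$.

Let $m=n$ and $s,t\in C_n$. Let $a\le2^n$ be maximal such that the first $a$ digits of $s$ and $t$ agree.

If $a=2^n$, then $\ell_{n+1}=\Lambda_n(s-t)=1$. If $a<2^n$, then (W) and the differing digit give $a\le2^n\ell_{n+1}\le a+1$. In that case the definition of $C_n$ also gives
$$Q_n^{-a-2}\le\rho_nQ_n^{-a-1}\le\|s-t\|\le Q_n^{-a},$$
so $a\le2^n\Lambda_n(s-t)\le a+2$.

In both cases $|\ell_{n+1}-\kappa_n(s-t)|\le3\cdot2^{-n}$. Off $C_n\times C_n$ we have $|W|\le2^{-n}$. Together with (9), this shows that for all $\xi,\xi'$,
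$$|W\ell_{r+1}-\delta_{mn}W\kappa_n(s-t)|\le3\cdot2^{-r}.\tag{14}$$

**Step 6: telescoping.** Fix $J\ge1$. Let $H^{(J)}$ be the sum of the following kernels:

- $\sum_{k<J}h_k$;
- the diagonal blocks $w_n(s)w_n(t)\kappa_n(s-t)$ with $n<J$;
- $W\ell_J$ on $\Omega_J\times\Omega_J$, extended by zero.

Each has finite rank. For the last one, this is because $\ell_J$ depends only on the letters at times in $D_{\le J}$, and these take finitely many values.

Off $\Omega_J\times\Omega_J$ we have $H=H^{(J)}$. On $\Omega_J\times\Omega_J$,
$$H-H^{(J)}=\sum_{k=J}^r\big(h_k-W(\ell_k-\ell_{k+1})\big)+\big(\delta_{mn}W\kappa_n(s-t)-W\ell_{r+1}\big).$$
By (13) and (14), $\sup|H-H^{(J)}|\le61\cdot2^{-J}$. ∎

## 4. Proof of Theorem B

**Splitting the kernel.** For a kernel $A$ whose blocks are trigonometric polynomials, and for $z\in\mathbb C$, define
$$A^z_{mn}(s,t)=\sum_{\mu,\nu}\widehat{A_{mn}}(\mu,\nu)\,e^{-z(m\mu+n\nu)}\,e(\mu s+\nu t),\qquad A^\vee_{mn}(s,t)=A_{nm}(-t,-s).$$
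Then $(A^\vee)^z=(A^{-z})^\vee$. For imaginary $z$, the block $A^z_{mn}$ is a translate of $A_{mn}$.

Put
$$c_n=\Big(\int w_n\Big)^2,\qquad K_{mn}(s,t)=\delta_{mn}\,c_n\,\kappa_n(s-t),\qquad U=H-K.$$
The kernels $K$ and $U$ are bounded, and $K^z=K^\vee=K$.

Every frequency $(\mu,\nu)$ of $U_{mn}$ satisfies $m\mu+n\nu\ge\max(m,n)$. Indeed, the kernels $h_k$ have $\mu,\nu\ge1$, and the diagonal term $(w_n(s)w_n(t)-c_n)\kappa_n(s-t)$ has $\mu+\nu\ge1$. The Schwarz lemma in the variable $e^{-z}$ gives
$$\sup|U^\alpha_{mn}|\le e^{-\alpha\max(m,n)}\sup|U|\qquad(\alpha\ge0).\tag{15}$$
Each block has finite rank, so $U^\alpha$ is approximable for $\alpha>0$.

Now let $A=K+U+(U^1)^\vee$. Then
$$A^\alpha=K+U^\alpha+(U^{1-\alpha})^\vee\qquad(0\le\alpha\le1).\tag{16}$$
In particular, $A^0=H+(U^1)^\vee$ and $A^1=H^\vee+U^1$ are approximable.

**The couples.** We use variants of the Fourier couples of Janson [15] and of Cwikel, Krugljak and Mastyło [8]. Consider sequences $f=(f_n)_{n\ge1}$ of formal Fourier series, with the topology of coefficientwise convergence. Let $M^z$ multiply $\widehat{f_n}(\nu)$ by $e^{-zn\nu}$. For imaginary $z$, it translates each $f_n$. With the obvious norms, put
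$$X_j=\{f:M^jf\in L^1(\Omega)\},\qquad Y_j=\{f:M^jf\in L^\infty(\Omega)\}\qquad(j=0,1).$$
Define $T$ by
$$\widehat{(Tf)_m}(\mu)=\sum_n\Big(\sum_\nu\widehat{A_{mn}}(\mu,\nu)\,\widehat{f_n}(-\nu)\Big).$$
The inner sum is finite. For $f\in X_j$ it equals $e^{jm\mu}$ times the $\mu$-th Fourier coefficient of $\int A^j_{mn}(\cdot,t)(M^jf)_n(t)\,dt$. So the outer sum converges absolutely, and $T$ is well defined on $X_0+X_1$.

For $0\le\alpha\le1$, the same computation shows that $M^\alpha TM^{-\alpha}$ is given by the kernel $A^\alpha$. The norm of an integral operator $L^1(\Omega)\to L^\infty(\Omega)$ is at most the supremum of the modulus of its kernel. Hence $T_0$ and $T_1$ are norm limits of finite-rank operators, and so are compact.

**Non-compactness.** Fix $\theta\in(0,1)$. If $y\in Y_\theta$ and $y_n$ is a trigonometric polynomial, then
$$|(M^\theta y)_n(0)|\le\|y\|_{Y_\theta}.\tag{17}$$
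To see this, take $g\in\mathcal F(Y_0,Y_1)$ with $g(\theta)=y$. Apply the three lines theorem to $z\mapsto(F_N*(M^zg(z))_n)(0)$, and let $N\to\infty$.

Let $\varphi_n$ be a Fejér kernel of such high order that $|(\kappa_n*\varphi_n)(0)-\kappa_n(0)|\le1/n$. Place it in the $n$-th coordinate and put $x^{(n)}=M^{-\theta}\varphi_n$. The analytic function $z\mapsto M^{-z}\varphi_n$ shows that $\|x^{(n)}\|_{X_\theta}\le1$. For $m<n$, (17) gives
$$\|Tx^{(n)}-Tx^{(m)}\|_{Y_\theta}\ge\Big|\int A^\theta_{nn}(0,t)\varphi_n(t)\,dt-\int A^\theta_{nm}(0,t)\varphi_m(t)\,dt\Big|.$$
By (15) and (16), the right side equals $|c_n\kappa_n(0)|+o(1)=1+o(1)$ as $n\to\infty$, uniformly in $m<n$. So $T_\theta$ is not compact. This proves the first version of the theorem.

**Reflexive spaces.** By the theorem of Figiel and Johnson [13, 16], every compact operator is a product of two compact operators through a separable reflexive space. Replace the middle space by its image in the target, with the quotient norm.

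Applied to $T_j$, this gives separable reflexive spaces $Z_j$, compactly embedded in $Y_j$, such that $T:X_j\to Z_j$ is bounded. Applied again to the inclusions $Z_j\subset Y_j$, it gives separable reflexive spaces $Z_j'$ with compact inclusions $Z_j\subset Z_j'\subset Y_j$. The operator $T_\theta$ factors through the inclusion $[Z_0,Z_1]_\theta\subset[Z_0',Z_1']_\theta$. So this inclusion is not compact for any $\theta$. ∎

## 5. Proof of Theorem C

Let $B=\ell^\infty(H^\infty)$, viewed as a subspace of $L^\infty(\Omega)$. As in Enflo's argument [11], we use trace-like functionals.

**$B$ fails the compact approximation property.** Put $y_n(t)=H(\cdot,(n,t))$. By (8), $y_n(t)\in B$. Since $H$ is approximable, the set $\mathcal K=\{y_n(t):(n,t)\in\Omega\}$ is relatively compact.

By (8) again, $y_n=a_n+b_n$, where $a_n$ and $b_n$ are $B$-valued trigonometric polynomials. Here $a_n(t)=\sum_{k\le n}h_k(\cdot,(n,t))$ has frequencies $\ge1$. The vector $b_n(t)$ is supported in the $n$-th coordinate, where it equals $w_n(\cdot)w_n(t)\kappa_n(\cdot-t)$.

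For a $B$-valued trigonometric polynomial $x(t)=\sum_\nu x_\nu e(\nu t)$ put
$$I_n(x)=\sum_\nu\int_{\mathbb T}x_\nu(n,t)\,e(\nu t)\,dt .$$
If all frequencies of $x$ are $\ge1$, then $I_n(x)=0$, because $x_\nu(n,\cdot)\in H^\infty$.

Also $|I_n(x)|\le\sup_t\|x(t)\|_B$. Indeed, for almost every $s$ this supremum bounds $|\sum_\nu x_\nu(n,s)e(\nu t)|$ for all rational $t$. By continuity it does so for all $t$, and in particular for $t=s$.

Let $S$ be a compact operator on $B$. For any points $t_n$, the vectors $b_n(t_n)$ are bounded and lie in different coordinates, so they tend weakly to $0$. Hence $\sup_t\|Sb_n(t)\|\to0$. Since $I_n(a_n)=I_n(Sa_n)=0$,
$$I_n(y_n-Sy_n)=I_n(b_n)-I_n(Sb_n)=c_n\kappa_n(0)+o(1)\longrightarrow1 .$$
Thus $\sup_{y\in\mathcal K}\|y-Sy\|\ge1$ for every compact $S$.

**Passing to $H^\infty$.** The compact approximation property passes to complemented subspaces. So it suffices that $B$ be isomorphic to a complemented subspace of $H^\infty$. This is due to Wojtaszczyk [23]; we include a short proof.

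Work with $H^\infty$ of the upper half-plane, and regard functions on $\mathbb T$ as periodic functions on $\mathbb R$. Let $\psi(x)=(x+i)^{-2}$. By Poisson summation,
$$\Pi(x):=\sum_{k\in\mathbb Z}\psi(x+k)^2=\frac{(2\pi)^4}{6}\sum_{\nu\ge1}\nu^3e^{-2\pi\nu}e(\nu x).$$
The first coefficient exceeds the sum of the others. So $\Pi$ is $e(x)$ times an invertible element of $H^\infty(\mathbb T)$. For a positive integer $L$ define
$$(Jf)(x)=\sum_n\psi(x-nL)f_n(x),\qquad(RF)_n(x)=\frac1{\Pi(x)}\sum_{k\in\mathbb Z}\psi(x+k-nL)F(x+k).$$

The map $J:B\to H^\infty$ is bounded. The Fourier transform of a function in the analytic Hardy space $H^1(\mathbb R)$ vanishes on $(-\infty,0]$ (see [12, Chapter 11]), so its periodization has only frequencies $\ge1$. Hence $R$ maps $H^\infty$ boundedly into $B$. Finally,
$$\|RJ-I\|\le C\sup_x\sum_{m\ne0}\sum_{k}|\psi(x+k)\,\psi(x+k-mL)|=O(L^{-2}).$$
For large $L$, the operator $RJ$ is invertible. Then $J(RJ)^{-1}R$ is a projection of $H^\infty$ onto a copy of $B$. ∎
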